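\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\title{Two-sided bounds for efficiency and localisation\\ of the first Dirichlet eigenfunction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
The efficiency $E(\Om)$ of the first Dirichlet eigenfunction of $\Om\subset\R^m$ is estimated from both sides by means of the eigenvalues of cross-sections. We prove that (i) for every bounded, convex $\Om$ in every dimension, $E(\Om)$ is comparable to $L_1\cdots L_m/|\Om|$ for explicit lengths $L_j$, which gives a necessary and sufficient condition for localisation, (ii) the same construction determines the shape and position of the half-maximum level set, answering a question of Beck, and also the order of the spectral gap, (iii) the upper bound of van den Berg, Della Pietra, di Blasio and Gavitone for horn-shaped sets holds without logarithms and without hypotheses on the shape, (iv) there are matching upper and lower bounds for a class of non-convex horns. The main tool is a sharp inequality of Brunn-Minkowski type between a convex set and its cross-sections.
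\end{abstract}

\section{Introduction\label{sec1}}

Let $\Om\subset\R^m$, $m\ge2$, be open and connected with $0<|\Om|<\infty$, and let $\lambda(\Om)=\lambda_1(\Om)<\lambda_2(\Om)\le\dots$ be its Dirichlet eigenvalues. We write $u_\Om$ for the positive first eigenfunction, normalised by $\|u_\Om\|_2=1$ and extended by $0$ to $\R^m$. The fraction of $\Om$ occupied by $u_\Om$ is measured by the \emph{efficiency} and by the \emph{participation ratio},
\begin{equation*}
E(\Om)=\frac{\|u_\Om\|_1}{|\Om|\,\|u_\Om\|_\infty},\qquad P(\Om)=\frac{\|u_\Om\|_1^2}{|\Om|}.
\end{equation*}
Since $1\le\|u_\Om\|_1\|u_\Om\|_\infty$, we have $E(\Om)\le P(\Om)\le1$. Below, $X\lesssim Y$ means $X\le CY$ with $C$ depending on $m$ only, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. Dependence on a further parameter is shown by a subscript, or is announced in the proof.

Payne and Stakgold \cite{PS} proved that $E(\Om)\le2/\pi$ for convex $\Om$; see \cite{DP} for recent refinements. Our subject is the size of $E$ and $P$ when they are small. A sequence $(u_{\Om_n})$ \emph{localises} if there are measurable $A_n\subset\Om_n$ with $|A_n|/|\Om_n|\to0$ and $\int_{A_n}u_{\Om_n}^2\to1$. Van den Berg, Della Pietra, di Blasio and Gavitone showed that this is equivalent to $P(\Om_n)\to0$ (Lemma 3 in \cite{BDDG}). Their main result, Theorem 6 in \cite{BDDG}, is an upper bound for $P$ on horn-shaped sets in terms of the eigenvalues of the cross-sections. It contains logarithmic factors, and gives $O(n^{-2/3}\log n)$ for a rhombus with diagonals $1$ and $n$. Van den Berg and Bucur \cite{BB} subsequently proved localisation for a large class of stretched, possibly non-convex horns with homothetic cross-sections. These results are sufficient conditions for localisation.

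In the opposite direction, Beck \cite{B3} proved that if $\Om$ is convex, and its John ellipsoid has semi-axes $a_1\ge\dots\ge a_m$, then
\begin{equation}\label{beck}
E(\Om)\ge\frac1{|\Om|\,\|u_\Om\|_\infty^2}\gtrsim\prod_{j=1}^m\Big(\frac{a_m}{a_j}\Big)^{2/3}.
\end{equation}
The case $m=2$ is due to \cite{GMS}. As boxes show, \eqref{beck} cannot be reversed. For planar convex sets the true order follows from the work of Jerison \cite{J} and of Grieser and Jerison \cite{GJ}, who described $u_\Om$ by means of a geometric length scale. Beck obtained analogous results for a class of planar Schr\"odinger operators \cite{B1}, and for a class of flat sets in $\R^3$ (see the account in \cite{B2}). In \cite{B3} he asked how to construct length scales which control the shape of $u_\Om$ in higher dimensions. Our main result, Theorem \ref{the3}, does this for all convex sets. We begin with the notation, and with the setting of \cite{BDDG}.

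\begin{definition}\label{def1}
If $S$ is an open subset of an affine subspace of $\R^m$, then $\mu(S)$ is the bottom of the spectrum of its Dirichlet Laplacian in that subspace, with $\mu(\emptyset)=\infty$, and $\mu(S)=0$ if $S$ is a point. We write $|\cdot|_k$ for $k$-dimensional measure. For a unit vector $\theta$ let $\Om(\theta,t)=\{x\in\Om:x\cdot\theta=t\}$, and
\begin{gather*}
\mu_\Om(\theta)=\inf_{t\in\R}\mu(\Om(\theta,t)),\qquad \delta_\Om(\theta)=\lambda(\Om)-\mu_\Om(\theta),\\
L_\Om(\theta)=\sup\big\{l>0:\big|\{t:\mu(\Om(\theta,t))\le\mu_\Om(\theta)+l^{-2}\}\big|_1\ge l\big\}.
\end{gather*}
Let $e_1,\dots,e_m$ be the standard basis, and let $\Om(t)=\{x'\in\R^{m-1}:(t,x')\in\Om\}$. As in \cite{BDDG}, $\Om$ is \emph{horn-shaped} if $\Om(t)\subset\Om(s)$ whenever $0<s<t$ or $t<s<0$. It is \emph{nested} if, for all $a<b$, one of the sets $\Om(a),\Om(b)$ lies in $\bigcap_{a\le t\le b}\Om(t)$. Finally,
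\begin{equation*}
\ell(\Om)=\sup\big\{l>0:\big|\{t:\mu(\Om(t))\le\lambda(\Om)+l^{-2}\}\big|_1\ge l\big\}.
\end{equation*}
\end{definition}

The definition of $L_\Om$ is modelled on that in \cite{J}. Both $L_\Om(\theta)$ and $\ell(\Om)$ are finite, by the Faber-Krahn inequality for the cross-sections. A compact subset of a cross-section stays in $\Om$ under small rigid motions, so $\mu(\Om(\theta,t))$ and $\mu_\Om(\theta)$ are upper semicontinuous.

\begin{theorem}\label{the1}
Let $\Om$ be open and connected with $|\Om|<\infty$ and $A:=\sup_t|\Om(t)|_{m-1}<\infty$.
\begin{enumerate}
\item[\textup{(i)}] If $\Lambda\ge\lambda(\Om)$ and $\mu_0\le\mu_\Om(e_1)$, then
\begin{equation}\label{nolog}
P(\Om)\le\frac{4A}{|\Om|}\,\big|\{t:\mu(\Om(t))-\mu_0\le2(\Lambda-\mu_0)\}\big|_1.
\end{equation}
\item[\textup{(ii)}] If $\Om$ is horn-shaped, then $P(\Om)\le5A\,\ell(\Om)/|\Om|$.
\item[\textup{(iii)}] If $\Om$ is horn-shaped and nested, every $\Om(t)$ is convex, and $A\lambda(\Om)^{(m-1)/2}\le R$, then
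\begin{equation*}
E(\Om)\asymp_RP(\Om)\asymp_R\frac{A\,\ell(\Om)}{|\Om|}.
\end{equation*}
\end{enumerate}
\end{theorem}

Part (i) contains Theorem 6 in \cite{BDDG}. That theorem assumes that $\Om$ is horn-shaped and that $\mu_0=\mu(\bigcup_t\Om(t))$ satisfies $\mu_0\ge(m-1)(\Lambda-\mu_0)$. It bounds $P(\Om)$ by the sum of $2\varepsilon$, a further non-negative term, and a term which is at least
\begin{equation*}
\frac{4A}{|\Om|}\,\big|\big\{t:\mu(\Om(t))-\mu_0\le2(\Lambda-\mu_0)\log\big(\varepsilon^{-1}|\Om|\mu(\Om(t))^{m/2}\big)\big\}\big|_1.
\end{equation*}
In the non-trivial range $\varepsilon<\frac12$ the logarithm exceeds $1$, because $|\Om|\lambda(\Om)^{m/2}\ge(2\pi m/e)^{m/2}$. Part (iii) applies to open sets $\{x'\in r(x_1)\omega\}$ with $\omega\ni0$ convex and $r$ unimodal, such as the horns in \cite{BB}. We do not claim a lower bound for arbitrary horn-shaped sets.

The cross-sections of a convex set need not be nested, and may themselves be elongated on many scales. The next theorem is what allows us to handle this. We write $\nabla_V$ for the component of the gradient in a linear subspace $V$.

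\begin{theorem}\label{the2}
Let $\Om\subset\R^m$ be open, bounded and convex, let $V$ be a linear subspace, and let $\mu_V=\inf_x\mu(\Om\cap(x+V))$. Then
\begin{equation}\label{mink}
\mu_V\le\|\nabla_Vu_\Om\|_2^2\le\lambda(\Om)^{2/3}\mu_V^{1/3},
\end{equation}
and hence
\begin{equation}\label{third}
\tfrac13(\lambda(\Om)-\mu_V)\le\|\nabla_{V^\perp}u_\Om\|_2^2\le\lambda(\Om)-\mu_V.
\end{equation}
For hyperplanes $V$, both constants in \eqref{third} are optimal for every $m\ge2$.
\end{theorem}

The upper bound in \eqref{third} is elementary, and was used in \cite{B3}; the point is the lower bound. If $\Om$ has a chord of length $d$ parallel to $\theta$, then \eqref{mink} gives $\|\theta\cdot\nabla u_\Om\|_2^2\le(\pi\lambda(\Om)/d)^{2/3}$. This is the gradient estimate behind \eqref{beck}, with an explicit constant independent of $m$.

\begin{definition}\label{def2}
Let $\Om\subset\R^m$ be open, bounded and convex, and put $S_0=\Om$. For $j=1,\dots,m$ apply Definition \ref{def1} to $S_{j-1}$ in its affine hull, as follows. Choose a unit vector $\theta_j$ parallel to $S_{j-1}$ which maximises $\mu_{S_{j-1}}(\theta)$, put $L_j=L_{S_{j-1}}(\theta_j)$, and choose any cross-section $S_j$ of $S_{j-1}$ perpendicular to $\theta_j$ with
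\begin{equation*}
\mu(S_j)\le\mu_{S_{j-1}}(\theta_j)+L_j^{-2}.
\end{equation*}
Then $\theta_1,\dots,\theta_m$ are orthonormal, $S_{m-1}$ is a segment of length $L_m$, and $S_m$ is a point $x_*$. We put $Q=\{\sum_jt_j\theta_j:|t_j|<L_j\}$.
\end{definition}

The construction uses neither $u_\Om$ nor $\lambda(\Om)$, but only eigenvalues of sets of lower dimension. For $m=2$ it uses only lengths of chords.

\begin{theorem}\label{the3}
Let $\Om\subset\R^m$ be open, bounded and convex. For any choices made in Definition \textup{\ref{def2}} the following hold.
\begin{enumerate}
\item[\textup{(i)}]
\begin{equation}\label{main}
E(\Om)\asymp P(\Om)\asymp\frac1{|\Om|\,\|u_\Om\|_\infty^2}\asymp\frac{L_1\cdots L_m}{|\Om|}\asymp\frac1{|\Om|}\int_{\mathbb S^{m-1}}\delta_\Om(\theta)^{-m/2}\,d\theta.
\end{equation}
\item[\textup{(ii)}] Let $K_\Om=\{u_\Om>\frac12\|u_\Om\|_\infty\}$. There are $x_0\in\Om$, and $c,C>0$ depending on $m$ only, such that
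\begin{equation*}
x_0+cQ\subset K_\Om\subset x_*+CQ.
\end{equation*}
\item[\textup{(iii)}] $\lambda_2(\Om)-\lambda_1(\Om)\asymp\min_\theta\delta_\Om(\theta)\asymp L_1^{-2}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor1}
\textup{(i)} For open, bounded, convex sets $\Om_n\subset\R^m$, localisation of $(u_{\Om_n})$ is equivalent to $E(\Om_n)\to0$, and to $L_1(\Om_n)\cdots L_m(\Om_n)/|\Om_n|\to0$.

\textup{(ii)} If $\Om$ is open, bounded and convex with inradius $\rho$, and $\Om\subset\{(x_1,x'):|x'|<R\rho\}$, then
\begin{equation*}
E(\Om)\asymp P(\Om)\asymp_R\frac{L_\Om(e_1)}{\operatorname{diam}(\Om)}.
\end{equation*}
\end{corollary}

The first two examples give the exact order in Examples 8, 9 and 10 of \cite{BDDG}. For those sets which are both planar and convex, this can also be extracted from \cite{GJ}.

\begin{example}\label{exa1}
If $\Om_n$ is a convex quadrilateral with perpendicular diagonals of lengths $1$ and $n$, then $E(\Om_n)\asymp P(\Om_n)\asymp n^{-2/3}$. If $R_n=\{2|x_1|/n+2|x_2|<1\}$, and $\Om_n$ is open and connected with $R_n\cap\{x_1>0\}\subset\Om_n\subset R_n$, then $P(\Om_n)\asymp n^{-2/3}$.
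\end{example}

\begin{example}\label{exa2}
If $\alpha>0$ and $\Om_n=\{(x_1,x')\in\R^m:|2x_1/n|^\alpha+|x'|^\alpha<1\}$, then $E(\Om_n)\asymp_\alpha P(\Om_n)\asymp_\alpha n^{-2/(\alpha+2)}$. If $\alpha\ge1$, $a_1\ge\dots\ge a_m>0$ and $\Om=\{\sum_j|x_j/a_j|^\alpha<1\}$, then
\begin{equation*}
E(\Om)\asymp_\alpha\prod_{j=1}^m\Big(\frac{a_m}{a_j}\Big)^{2/(\alpha+2)}.
\end{equation*}
\end{example}

\begin{example}\label{exa3}
The tetrahedra $\{|x_2|<1+x_1/n,\ |x_3|<1-x_1/n\}$ have $E\asymp n^{-1/2}$, while the tetrahedra $\{x_1,x_2,x_3>0,\ x_1/n+x_2+x_3<1\}$ have $E\asymp n^{-2/3}$. So even among simplices the order of $E$ is not determined by the orders of the John semi-axes.
\end{example}

\begin{example}\label{exa4}
If $\Om_n=\big((-n,n)\times(0,1)\big)\cup\big((-1,1)\times(0,1+n^{-1})\big)$, then $E(\Om_n)\asymp1$, while the last expression in \eqref{main} is $O(n^{-1/2})$. So Theorem \ref{the3}(i) does not extend to horn-shaped sets.
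\end{example}

Section \ref{sec2} contains the proof of Theorem \ref{the1}, and Section \ref{sec3} that of Theorem \ref{the2}. Theorem \ref{the3} and Corollary \ref{cor1} are proved in Section \ref{sec4}, and the examples are verified in Section \ref{sec5}.

\section{Proof of Theorem \ref{the1}\label{sec2}}

From now on we write $u=u_\Om$, $\lambda=\lambda(\Om)$, $\delta=\delta_\Om$, $\mu(t)=\mu(\Om(t))$, $\|\cdot\|=\|\cdot\|_2$ and $\partial_\theta=\theta\cdot\nabla$. For $\varphi\in H_0^1(\Om)$ let
\begin{equation*}
\cE(\varphi)=\|\nabla\varphi\|^2-\lambda\|\varphi\|^2\ge0.
\end{equation*}
For almost every $t$ the restriction of $\varphi$ belongs to $H^1_0(\Om(\theta,t))$. The variational principle on these cross-sections gives
\begin{equation}\label{slice}
\|\partial_\theta\varphi\|^2+\int_\Om\big(\mu(\Om(\theta,x\cdot\theta))-\mu_\Om(\theta)\big)\varphi^2\le\cE(\varphi)+\delta(\theta)\|\varphi\|^2.
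\end{equation}
In particular $\delta(\theta)\ge\|\partial_\theta u\|^2>0$. Integrating $\partial_1(\varphi^2)$ on both sides of $\{x_1=t\}$ gives
\begin{equation}\label{trace}
\int_{\R^{m-1}}\varphi(t,x')^2\,dx'\le\|\varphi\|\,\|\partial_1\varphi\|.
\end{equation}
Let $F(t)=(\int u(t,x')^2dx')^{1/2}$. Then $F\in H^1(\R)$, $\int F^2=1$, and almost everywhere $FF'=\int u\,\partial_1u\,dx'$ and $F'^2\le\int(\partial_1u)^2dx'$. Moreover,
\begin{equation}\label{L1}
\|u\|_1\le A^{1/2}\int_\R F.
\end{equation}

\begin{lemma}\label{lemL}
For every unit vector $\theta$, $L_\Om(\theta)\ge\frac12\delta(\theta)^{-1/2}$.
\end{lemma}
\begin{proof}
We may take $\theta=e_1$. Let $G=\{t:\mu(t)\le\mu_\Om(e_1)+2\delta(e_1)\}$. By \eqref{slice} with $\varphi=u$ we have $\int_GF^2\ge\frac12$, and by \eqref{trace}, $F^2\le\delta(e_1)^{1/2}$. So $|G|_1\ge l:=\frac12\delta(e_1)^{-1/2}$, and $2\delta(e_1)\le l^{-2}$.
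\end{proof}

The next lemma is a weak form of Carleman's differential inequality $F''\ge(\mu-\lambda)F$. Such inequalities are a classical source of decay estimates; see for example \cite{NDG}.

\begin{lemma}\label{lemC}
If $\tau>0$, and if $\zeta\equiv1$ or $0\le\zeta\in C_c^\infty(\R)$, then, with $\infty\cdot0=0$,
\begin{equation}\label{carl}
\int_\R\zeta\,(\mu-\lambda)\frac{F^2}{F+\tau}+\int_\R\zeta'\frac{FF'}{F+\tau}\le0.
\end{equation}
In particular $F''\ge l^{-2}F$ as distributions on any open set where $\mu\ge\lambda+l^{-2}$.
\end{lemma}
\begin{proof}
The function $\gamma=\zeta/(F+\tau)$ is bounded, and $\gamma'\in L^2(\R)$. By \eqref{trace}, multiplication by $\gamma(x_1)$ is bounded on $H_0^1(\Om)$. Testing the equation for $u$ with $\gamma u$ gives
\begin{equation*}
\lambda\int\gamma F^2\ge\int\gamma\,(\mu F^2+F'^2)+\int\zeta'\frac{FF'}{F+\tau}-\int\gamma\,\frac{F}{F+\tau}F'^2,
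\end{equation*}
which implies \eqref{carl}. The last assertion follows by letting $\tau\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{the1}}]
(i) Let $G$ be the set in \eqref{nolog}, and let $F_\tau=F^2/(F+\tau)\in L^1(\R)$. By \eqref{carl} with $\zeta\equiv1$,
\begin{equation*}
2(\Lambda-\mu_0)\int_{\R\setminus G}F_\tau\le\int_\R(\mu-\mu_0)F_\tau\le(\Lambda-\mu_0)\int_\R F_\tau.
\end{equation*}
Hence $\int_\R F_\tau\le2\int_GF\le2|G|_1^{1/2}$. Now let $\tau\downarrow0$ and use \eqref{L1}.

(ii) Let $l>\ell(\Om)$. As $\mu$ is monotone on either side of $0$, there are $a\le0\le b$ with $b-a\le l$ such that $\mu>\lambda+l^{-2}$ outside $[a,b]$. Since $F$ vanishes at infinity, Lemma \ref{lemC} and the maximum principle give $F(s)\le F(t)e^{-(s-t)/l}$ for $b\le t\le s$. Therefore
\begin{equation*}
\Big(\int_b^\infty F\Big)^2=2\int_b^\infty F(t)\int_t^\infty F(s)\,ds\,dt\le2l\int_b^\infty F^2.
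\end{equation*}
The same holds on $(-\infty,a)$, and $(\int_a^bF)^2\le l\int_a^bF^2$. By Cauchy-Schwarz, $(\int_\R F)^2\le5l$. Let $l\downarrow\ell(\Om)$ and use \eqref{L1}.

(iii) We scale so that $\lambda=1$ and $A\le R$, and allow constants to depend on $R$. Put $U=\|u\|_\infty$ and $l=\ell(\Om)/2$. By (ii) it suffices to show that $\|u\|_1\gtrsim lU$.

Since $-\Delta u\le u$ in $\R^m$, we have $u(x)\lesssim\|u\|_{L^2(B(x,1))}$ (Theorem 8.17 in \cite{GT}). So $U\lesssim\min\{1,\max F\}$, and by (ii), $1\le U^2\|u\|_1^2\lesssim l$. Each $\Om(t)$ is convex and, as $\Om$ is nested, contains all cross-sections on one side of $t$. So each boundary point lies on the edge of a right-angled wedge disjoint from $\Om$. By the boundary H\"older estimate under an exterior cone condition (Theorem 8.27 in \cite{GT}), $u$ is continuous on $\R^m$, and
\begin{equation}\label{hold}
u(x)\lesssim U\operatorname{dist}(x,\partial\Om)^\kappa,\qquad\kappa=\kappa(m)>0.
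\end{equation}

The set $G=\{t:\mu(t)\le1+l^{-2}\}$ is an interval of length at least $l$. By Lemma \ref{lemC}, $F$ attains its maximum at some $t_0\in\overline G$. There is $p\in\R^{m-1}$ with $u(t_0,p)\ge A^{-1/2}F(t_0)\gtrsim U$. By \eqref{hold} there is $r\asymp1$, with $r\le l/4$, such that $(t_0-3r,t_0+3r)\times B(p,r)\subset\Om$. Choose $[a,b]\subset G$ of length $l/2$ at distance at most $r$ from $t_0$, and then $t_1$ with
\begin{equation*}
[t_1-r,t_1+r]\subset[a,b]\cap[t_0-3r,t_0+3r].
\end{equation*}
Let $\omega$ be the smaller of $\Om(a),\Om(b)$. Then $[a,b]\times\omega\subset\Om$, and $\mu(\omega)\le1+l^{-2}\lesssim1$. Let $\psi$ be the first eigenfunction of $\omega$, with $\psi(q)=\max\psi=1$. The analogue of \eqref{hold} for the convex set $\omega$ gives $\operatorname{dist}(q,\partial\omega)\gtrsim1$. The convex set $\Om(t_1)$ contains $B(p,r)$ and $q$, and has measure at most $R$, so $|p-q|\lesssim1$. By convexity of the cross-sections, the polygonal path through $(t_0,p),(t_1,p),(t_1,q)$ stays at distance $\gtrsim1$ from $\partial\Om$. Its length is $\lesssim1$. Harnack's inequality, for $u$ along this path and for $\psi$ near $q$, gives
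\begin{equation*}
g(t_1)\gtrsim U,\qquad\text{where }g(t)=\int_\omega u(t,x')\psi(x')\,dx'.
\end{equation*}
The extension of $\psi$ by $0$ satisfies $-\Delta\psi\le\mu(\omega)\psi$ in $\R^{m-1}$. Testing the equation for $u$ with $\zeta(x_1)\psi(x')$, $0\le\zeta\in C_c^\infty(a,b)$, therefore gives $g''\le(\mu(\omega)-1)g\le l^{-2}g$ on $(a,b)$. By reflection we may assume that $b-t_1\ge l/4$. As $g(b)\ge0$, the maximum principle gives
\begin{equation*}
g(t)\ge g(t_1)\frac{\sinh((b-t)/l)}{\sinh((b-t_1)/l)},\qquad t_1\le t\le b.
\end{equation*}
Hence $\|u\|_1\ge\int_{t_1}^bg\gtrsim lU$.
\end{proof}

\section{Proof of Theorem \ref{the2}\label{sec3}}

Let $1\le k\le m-1$, and write $x=(y,z)\in\R^k\times\R^{m-k}$. For use in Section \ref{sec4} we include a smooth, convex potential $W=W(z)\ge0$. If $D$ is an open, bounded, convex set in $\R^m$ or in $\R^{m-k}$, then $\lambda_W(D)$ denotes the first Dirichlet eigenvalue of $-\Delta+W$ on $D$. The positive eigenfunction is smooth in $D$, and tends to $0$ at $\partial D$. By Brascamp and Lieb (Section 6 in \cite{BL}) it is log-concave, and
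\begin{equation}\label{BM}
\lambda_W((1-s)D+sD')\le(1-s)\lambda_W(D)+s\lambda_W(D'),\qquad0\le s\le1.
\end{equation}
Colesanti \cite{C} proved the Brunn-Minkowski inequality for $\lambda$ by forming the infimal convolution of the negative logarithms of two eigenfunctions. We apply this idea to two sets of different dimensions. The resulting error involves only the derivatives in the missing directions.

\begin{lemma}\label{lemM}
Let $D\subset\R^m$ and $S\subset\R^{m-k}$ be open, bounded and convex, and let $v$ and $\psi$ be their first eigenfunctions for $-\Delta+W$, with maximum $1$. Let $y_0\in\R^k$ and $0<s\le\frac16$. On $D_s=(1-s)D+s(\{y_0\}\times S)$ define
\begin{equation*}
w(x)=\sup\{v(a)^{1-s}\psi(b)^s:a\in D,\ b\in S,\ (1-s)a+s(y_0,b)=x\}.
\end{equation*}
Then $w$ is log-concave, $w\in H_0^1(D_s)$, and
\begin{equation}\label{energy}
\int(|\nabla w|^2+Ww^2)-3s\|\nabla_yw\|^2\le\Lambda_s\|w\|^2,\qquad\Lambda_s:=(1-s)\lambda_W(D)+s\lambda_W(S).
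\end{equation}
\end{lemma}
\begin{proof}
The functions $f=-\log v$ and $g=-\log\psi$ are smooth, convex and non-negative, have compact sublevel sets, and satisfy
\begin{equation}\label{ricc}
\Delta f=\lambda_W(D)-W+|\nabla f|^2,\qquad\Delta g=\lambda_W(S)-W+|\nabla g|^2.
\end{equation}
So $h=-\log w$ is convex on the open set $D_s$ and has compact sublevel sets, and the supremum defining $w(x)$ is attained at some $(a,b)\in D\times S$. At such a pair $\nabla_zf(a)=\nabla g(b)$. For small $\xi=(\xi_y,\xi_z)$,
\begin{equation}\label{touch}
h(x+\xi)\le(1-s)f\Big(a+\Big(\frac{\xi_y}{1-s},\xi_z\Big)\Big)+sg(b+\xi_z),
\end{equation}
with equality at $\xi=0$. When $x$ ranges over a compact subset of $D_s$, the pairs $(a,b)$ stay in a compact subset of $D\times S$. Thus $h$ is locally semiconcave as well as convex, and so $h\in C^{1,1}_{\rm loc}(D_s)$. By \eqref{touch}, $\nabla h(x)=\nabla f(a)$ and $\nabla_zh(x)=\nabla g(b)$. Comparing second derivatives in \eqref{touch}, and using \eqref{ricc} and the convexity of $W$, we find for almost every $x$,
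\begin{align*}
(1-s)^2\Delta_yh+\Delta_zh&\le(1-s)\Delta f(a)+s\Delta g(b)\\
&\le\Lambda_s-W(z)+(1-s)|\nabla_yh|^2+|\nabla_zh|^2.
\end{align*}
For $\tau>0$ we multiply by $w(w-\tau)_+$. This function is Lipschitz with compact support in $D_s$, and its gradient on $\{w>\tau\}$ is $-(2w^2-\tau w)\nabla h$. Integration by parts gives
\begin{equation*}
\int_{\{w>\tau\}}\Big[\big((1-s)(1-2s)w^2+s(1-s)\tau w\big)|\nabla_yh|^2+w^2|\nabla_zh|^2\Big]\le\int(\Lambda_s-W)\,w(w-\tau)_+.
\end{equation*}
The left-hand side is at least $\int_{\{w>\tau\}}\big((1-3s)|\nabla_yw|^2+|\nabla_zw|^2\big)$. So the functions $(w-\tau)_+$ are bounded in $H_0^1(D_s)$, and both remaining assertions follow as $\tau\downarrow0$.
\end{proof}

\begin{lemma}\label{lemV}
Let $D,S$ be as in Lemma \textup{\ref{lemM}}, with $\{y_0\}\times S\subset D$. If $v$ is the positive first eigenfunction of $-\Delta+W$ on $D$ with $\|v\|=1$, then
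\begin{equation*}
\lambda_W(D)-\lambda_W(S)\le3\|\nabla_yv\|^2.
\end{equation*}
\end{lemma}
\begin{proof}
By convexity $D_s\subset D$, so $w_s=w/\|w\|\in H_0^1(D)$. By \eqref{energy},
\begin{equation*}
\lambda_W(D)\le\int(|\nabla w_s|^2+Ww_s^2)\le\frac{\Lambda_s}{1-3s}\longrightarrow\lambda_W(D),\qquad s\downarrow0.
\end{equation*}
Since $\lambda_W(D)$ is simple and isolated, and $w_s\ge0$, it follows that $w_s\to v$ in $H_0^1(D)$. Again by \eqref{energy},
\begin{equation}\label{limit}
s^{-1}(\lambda_W(D)-\Lambda_s)\le3\|\nabla_yw_s\|^2\longrightarrow3\|\nabla_yv\|^2.
\end{equation}
The left-hand side equals $\lambda_W(D)-\lambda_W(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{the2}}]
The cases $V=\{0\}$ and $V=\R^m$ are trivial, so let $V=\{y=0\}$. The first inequality in \eqref{mink} is the variational principle on each cross-section, integrated over $y$.

For the second, let $\{y_0\}\times S$ be a non-empty cross-section and let $\beta>0$. For small $s$ put $\alpha=(1-s\beta)/(1-s)$, and apply Lemma \ref{lemM}, with $W=0$, to $\alpha\Om$, $\beta S$ and $\beta y_0$. Since $(1-s)\alpha+s\beta=1$, the resulting $w$ lies in $H^1_0(\Om)$. Now
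\begin{equation*}
\Lambda_s=(1-s)\alpha^{-2}\lambda+s\beta^{-2}\mu(S)=\lambda-s\big((3-2\beta)\lambda-\beta^{-2}\mu(S)\big)+O(s^2).
\end{equation*}
The argument leading to \eqref{limit} applies on $\Om$, and gives $(3-2\beta)\lambda-\beta^{-2}\mu(S)\le3\|\nabla_yu\|^2$. Equivalently,
\begin{equation*}
3\|\nabla_zu\|^2\le2\beta\lambda+\beta^{-2}\mu(S).
\end{equation*}
Choosing $\beta=(\mu(S)/\lambda)^{1/3}$ and taking the infimum over $S$ proves \eqref{mink}. As $\lambda^{2/3}\mu_V^{1/3}\le\frac13(2\lambda+\mu_V)$, \eqref{third} follows.

Let $V=e_1^\perp$. Cylinders give equality on the right of \eqref{third}. For the left, let $\Om_a=\{|x_1|/a+|x'|<1\}$, $a\ge1$, and $\delta_a=\delta_{\Om_a}(e_1)$. Here $\mu(t)=\mu(0)(1-|t|/a)^{-2}$, with $\mu(0)$ independent of $a$. So $L_{\Om_a}(e_1)\lesssim a^{1/3}$, and $\delta_a\gtrsim a^{-2/3}$ by Lemma \ref{lemL}. Suppose that $\|\partial_1u_{\Om_a}\|^2\ge\kappa\delta_a$ for all $a$. For $b>1$ the test function $u_{\Om_a}(x_1/b,x')$ gives $\delta_{ab}\le(1-\kappa(1-b^{-2}))\delta_a$. Iteration forces $1-\kappa(1-b^{-2})\ge b^{-2/3}$, and $b\downarrow1$ yields $\kappa\le\frac13$.
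\end{proof}

\section{Proofs of Theorem \ref{the3} and Corollary \ref{cor1}\label{sec4}}

In this section $\Om$ is open, bounded and convex, and until Lemma \ref{lemS} we allow $m=1$. The function $f=\log(\|u\|_\infty/u)\ge0$ is convex, and $K_\Om=\{f<\log2\}$. By John's theorem we may choose Cartesian coordinates, and $M_1\ge\dots\ge M_m>0$, such that
\begin{equation*}
J\subset K_\Om\subset mJ,\qquad J=\{x:|x|_M<1\},\qquad|x|_M^2=\sum_jx_j^2/M_j^2.
\end{equation*}
Let $f(\bar x)=0$. Then $|\bar x|_M<m$, so $f\ge\log2$ where $|x-\bar x|_M=2m$. By convexity,
\begin{equation}\label{decay}
u(x)\le4\|u\|_\infty2^{-|x|_M/(2m)}.
\end{equation}
Since also $u>\frac12\|u\|_\infty$ on $J$, we obtain (compare Section 3 in \cite{B3})
\begin{equation}\label{mom}
\frac{\|u\|_1}{\|u\|_\infty}\asymp\|u\|_1^2\asymp\|u\|_\infty^{-2}\asymp|J|,\qquad\int|x|_M^2u^2\lesssim1.
\end{equation}
The task is to identify $J$. We do so through the norm
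\begin{equation*}
N(\xi)=N_\Om(\xi)=\|\xi\cdot\nabla u\|,\qquad\xi\in\R^m,
\end{equation*}
which by Theorem \ref{the2} satisfies
\begin{equation}\label{Nd}
N(\theta)^2\le\delta(\theta)\le3N(\theta)^2,\qquad|\theta|=1.
\end{equation}
For $\varphi\in C_c^\infty(\Om)$ we have the ground state representation $\cE(\varphi)=\int u^2|\nabla(\varphi/u)|^2$. By density and Fatou's lemma,
\begin{equation}\label{gs}
\|\nabla\varphi+\varphi\nabla f\|^2\le\cE(\varphi),\qquad\varphi\in H_0^1(\Om).
\end{equation}

The following lemma is the central step. One of its inequalities is the uncertainty principle. The other says that $u$ saturates that principle, up to a constant, in every direction.

\begin{lemma}\label{lemU}
$N(\xi)\asymp|\xi|_M$ for all $\xi\in\R^m$.
\end{lemma}
\begin{proof}
We have $\xi_j=-2\int x_ju\,\xi\cdot\nabla u$. So $|\xi_j|\lesssim M_jN(\xi)$ by \eqref{mom}, and $|\xi|_M\lesssim N(\xi)$. For the converse it suffices to prove that
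\begin{equation}\label{ind}
\sum_{i=1}^k\|\partial_iu\|^2\lesssim M_k^{-2},\qquad k=1,\dots,m.
\end{equation}
We use downward induction. The case $k=m$ holds because $\Om$ contains a ball of radius $M_m$. Let $k<m$, and assume \eqref{ind} for all larger indices. By \eqref{Nd},
\begin{equation}\label{hyp}
\delta(e_j)\lesssim M_j^{-2},\qquad j>k.
\end{equation}
Write $x=(y,z)\in\R^k\times\R^{m-k}$, $|y|_M=|(y,0)|_M$ and $|z|_M=|(0,z)|_M$. Put
\begin{equation*}
\eta=M_k^{-2},\quad W(z)=\eta|z|_M^2,\quad D=\Om\cap\{|y|_M<\tfrac12\},\quad D'=\Om\cap\{|y|_M<\tfrac14\}.
\end{equation*}
Let $v$ be the positive first eigenfunction of $-\Delta+W$ on $D$, with $\|v\|=1$. We first prove the desired bound for $v$, and then transfer it to $u$.

\smallskip\noindent\emph{Step 1: weighted bounds for $v$.}
Let $\chi=(\frac14-|y|_M)_+$. Then $|\nabla\chi|^2\le\eta$, so $\cE(\chi u)=\int|\nabla\chi|^2u^2\le\eta$. By \eqref{mom}, $\int Wu^2\lesssim\eta$ and $\|\chi u\|^2\gtrsim\|u\|_\infty^2|J|\gtrsim1$. Hence
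\begin{equation}\label{lamD}
\lambda\le\lambda_W(D)\le\lambda_W(D')\le\lambda+C\eta.
\end{equation}
As $\cE(v)+\int Wv^2=\lambda_W(D)-\lambda$, we get
\begin{equation}\label{vb}
\cE(v)\lesssim\eta,\qquad\|x_jv\|\lesssim M_j,\quad j>k.
\end{equation}
Let $j>k$. Testing the equation for $v$ with $x_j^2v$ gives
\begin{equation*}
\cE(x_jv)=1+\int(\lambda_W(D)-\lambda-W)x_j^2v^2\lesssim1+\eta M_j^2\lesssim1.
\end{equation*}
By \eqref{slice}, \eqref{hyp} and \eqref{vb} we have $\|\partial_j(x_jv)\|\lesssim1$. Then \eqref{gs} with $\varphi=x_jv$ yields
\begin{equation}\label{hardy}
\|v\,x_j\partial_jf\|\lesssim1,\qquad j>k.
\end{equation}

\smallskip\noindent\emph{Step 2: the $y$-derivatives of $v$.}
Let $x=(y,z)\in D$, and let $\sigma\in\R^k$ be a unit vector. The point $\tilde x=(y+\frac12M_k\sigma,0)$ lies in $J$. By convexity,
\begin{equation*}
1>f(\tilde x)\ge f(x)+\tfrac12M_k\,\sigma\cdot\nabla_yf(x)-z\cdot\nabla_zf(x).
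\end{equation*}
Since $f\ge0$, we have $M_k|\nabla_yf|\le2+2|z\cdot\nabla_zf|$ in $D$. By \eqref{hardy}, $\|v\nabla_yf\|^2\lesssim\eta$. With \eqref{gs} and \eqref{vb} this gives
\begin{equation}\label{vy}
\|\nabla_yv\|^2\lesssim\eta.
\end{equation}

\smallskip\noindent\emph{Step 3: return to $u$.}
Let $\nu(y)=\lambda_W(\{z:(y,z)\in\Om\})-\lambda$. By \eqref{BM} and domain monotonicity, $\nu$ is convex on the projection of $\Om$. Lemma \ref{lemV}, \eqref{lamD} and \eqref{vy} give
\begin{equation*}
\nu(y)\ge-C\eta,\qquad|y|_M<\tfrac12.
\end{equation*}
The variational principle on the cross-sections of $D'$ gives $\inf_{|y|_M<1/4}\nu\le\lambda_W(D')-\lambda$. So there is $y_0$ with $|y_0|_M<\frac14$ and $\nu(y_0)\le C\eta$. For any $y$ in the projection of $\Om$, let $s=(1+4|y|_M)^{-1}$. Then $|(1-s)y_0+sy|_M<\frac12$, so that $-C\eta\le(1-s)\nu(y_0)+s\nu(y)$. Thus
\begin{equation*}
\nu(y)\ge-2C\eta(1+4|y|_M).
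\end{equation*}
The variational principle on the cross-sections of $\Om$ reads $\int(|\nabla_zu|^2+Wu^2)\ge\lambda+\int\nu(y)u^2$. Hence, by \eqref{mom},
\begin{equation*}
\|\nabla_yu\|^2=\lambda-\|\nabla_zu\|^2\le\int(W-\nu(y))u^2\lesssim\eta.
\end{equation*}
This is \eqref{ind}.
\end{proof}

Let $\delta_*=\min_\theta\delta(\theta)$. By Lemma \ref{lemU} and \eqref{Nd},
\begin{equation}\label{vol}
\delta_*\asymp M_1^{-2},\qquad|J|\asymp|\{N<1\}|\asymp\int_{\mathbb S^{m-1}}\delta(\theta)^{-m/2}d\theta.
\end{equation}
By the Poincar\'e inequality of Kannan, Lov\'asz and Simonovits \cite{KLS} and Bobkov \cite{Bo}, every log-concave probability density $p$ on $\R^m$ satisfies
\begin{equation*}
\int g^2p-\Big(\int gp\Big)^2\le C\Big(\int|x|^2p\Big)\int|\nabla g|^2p,\qquad g\in C_c^\infty(\R^m),
\end{equation*}
with an absolute constant $C$. Take $p=u^2$ and $g=\varphi/u$. By \eqref{mom}, \eqref{vol} and density,
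\begin{equation}\label{gap}
\delta_*\Big(\|\varphi\|^2-\Big(\int\varphi u\Big)^2\Big)\lesssim\cE(\varphi),\qquad\varphi\in H_0^1(\Om).
\end{equation}

The next lemma lowers the dimension by one. For a cross-section $S$, the set $K_S\subset S$ and the norm $N_S$ are defined by the first eigenfunction of $S$.

\begin{lemma}\label{lemS}
Let $m\ge2$, and let $\theta$ be a unit vector with $\delta(\theta)\le R\delta_*$. Then
\begin{equation}\label{split}
L_\Om(\theta)\asymp_R\delta(\theta)^{-1/2},\qquad N(t\theta+\xi)\asymp_R\frac{|t|}{L_\Om(\theta)}+N(\xi),\quad t\in\R,\ \xi\perp\theta.
\end{equation}
If $S$ is a cross-section perpendicular to $\theta$ with $\mu(S)\le\lambda+3\delta(\theta)$, then
\begin{equation}\label{KS}
\sup_{b\in K_S}|b|_M\lesssim_R1,\qquad N_S(\xi)\asymp_RN(\xi),\quad\xi\perp\theta.
\end{equation}
\end{lemma}
\begin{proof}
Constants may depend on $R$. We start with \eqref{KS}. Apply Lemma \ref{lemM} to $\Om$ and $S$, with $W=0$ and $y=x\cdot\theta$. The resulting $w$ lies in $H_0^1(\Om)$, and by \eqref{energy} and \eqref{slice},
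\begin{equation*}
\cE(w)\le3s\|\partial_\theta w\|^2+3s\delta(\theta)\|w\|^2\le3s\cE(w)+6s\delta(\theta)\|w\|^2.
\end{equation*}
So $\cE(w)\le12sR\delta_*\|w\|^2$. By \eqref{gap} we can fix $s=s(m,R)\in(0,\frac16]$ such that $\int wu\ge\frac12\|w\|$.

Let $b\in K_S$. By its definition $w\le1$, and $w>\frac12$ on the ellipsoid $J_b=(1-s)J+sb$. Hence, by \eqref{mom},
\begin{equation}\label{overlap}
|J|^{1/2}\lesssim\|w\|\le2\int wu\le2\|u\|_1\lesssim|J|^{1/2}.
\end{equation}
By \eqref{decay} and \eqref{overlap} there is a constant $C$ with $\int_{\Om\setminus CJ}u\le\frac12\int wu$. Then $\int_{CJ}wu\gtrsim\|u\|_1$, so $w(a)\gtrsim1$ for some $a\in CJ$. By log-concavity, $w\gtrsim1$ on the convex hull of $a$ and $J_b$. This set has measure $\gtrsim|J|\,|sb-a|_M$. Since $\|w\|^2\lesssim|J|$, we conclude that $|sb-a|_M\lesssim1$, and so $|b|_M\lesssim1$.

By Lemma \ref{lemU} for $S$, the set $K_S$ contains a translate of $\{\xi\perp\theta:N_S(\xi)<c\}$. So the bound just proved gives $N(\xi)\asymp|\xi|_M\lesssim N_S(\xi)$. Conversely, let $\xi\perp\theta$ be a unit vector, and let $V=\{\theta,\xi\}^\perp$. The cross-sections of $S$ parallel to $V$ are cross-sections of $\Om$. By \eqref{third}, first for $S$ and then for $\Om$,
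\begin{equation*}
N_S(\xi)^2\le\mu(S)-\mu_V\le3\delta(\theta)+3N(\theta)^2+3N(\xi)^2\lesssim N(\xi)^2.
\end{equation*}
The last step uses $N(\theta)^2\le\delta(\theta)\le R\delta(\xi)\le3RN(\xi)^2$. This proves \eqref{KS}.

By \eqref{KS} and \eqref{vol}, every $t$ with $\mu(\Om(\theta,t))\le\lambda$ satisfies $|t|\lesssim M_1\lesssim\delta(\theta)^{-1/2}$. If $l\ge\delta(\theta)^{-1/2}$, then $\mu_\Om(\theta)+l^{-2}\le\lambda$. Hence $L_\Om(\theta)\lesssim\delta(\theta)^{-1/2}$, and Lemma \ref{lemL} gives the reverse inequality. Finally, by \eqref{Nd}, $N(\theta)\asymp1/L_\Om(\theta)$, and for $\xi\perp\theta$,
\begin{equation*}
N(t\theta+\xi)\ge(\delta_*/3)^{1/2}|t|\gtrsim|t|N(\theta).
\end{equation*}
The second part of \eqref{split} now follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{the3}}]
We show by induction on $m\ge1$ that
\begin{equation}\label{claim}
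N\Big(\sum_jt_j\theta_j\Big)\asymp\sum_j\frac{|t_j|}{L_j},\qquad K_\Om\subset x_*+CQ.
\end{equation}
If $m=1$, then $\Om$ is an interval of length $L_1$ containing $x_*$, and $N(\theta_1)=\pi/L_1$. Let $m\ge2$. We have $\delta(\theta_1)=\delta_*$, and by Lemma \ref{lemL},
\begin{equation*}
\mu(S_1)\le\mu_\Om(\theta_1)+4\delta(\theta_1)=\lambda+3\delta(\theta_1).
\end{equation*}
So Lemma \ref{lemS} applies with $R=1$. Together with the induction hypothesis for $S_1$, it gives the first part of \eqref{claim}. By Lemma \ref{lemU},
\begin{equation}\label{JQ}
cQ\subset J\subset CQ.
\end{equation}
Take $b\in K_{S_1}$. Then $b\in CQ$ by \eqref{KS}, and $b\in x_*+CQ$ by the induction hypothesis. So $x_*\in2CQ$, and $K_\Om\subset mJ\subset x_*+C'Q$. This completes the induction.

Part (ii) follows from \eqref{claim} and \eqref{JQ}, with $x_0$ the centre of $J$. Part (i) follows from \eqref{mom}, \eqref{vol} and \eqref{JQ}. For (iii), we have $\delta_*\asymp L_1^{-2}$ by \eqref{split}, and $\lambda_2-\lambda_1\gtrsim\delta_*$ by \eqref{gap}. Choose $t$ such that $\varphi=(x\cdot\theta_1-t)u$ is orthogonal to $u$. Then $\cE(\varphi)=1$, and $1=-2\int\varphi\,\partial_{\theta_1}u\le2\|\varphi\|\delta_*^{1/2}$. Hence $\lambda_2-\lambda_1\le\|\varphi\|^{-2}\le4\delta_*$.
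\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor1}}]
Part (i) follows from \eqref{main}, since localisation is equivalent to $P(\Om_n)\to0$. For (ii) we use the coordinates of the statement, scale so that $\rho=1$, and allow constants to depend on $R$. Then $N(\xi)\le\lambda^{1/2}|\xi|\lesssim|\xi|$. By Lemma \ref{lemU}, $\Om$ contains a translate of $\{N<c\}$, so $|\xi'|\lesssim N(\xi)$ for all $\xi=(\xi_1,\xi')$. For a unit vector $\xi$ it follows that
\begin{equation*}
N(e_1)\le(|\xi_1|+|\xi'|)N(e_1)\le N(\xi)+C|\xi'|\lesssim N(\xi).
\end{equation*}
Thus $\delta(e_1)\lesssim\delta_*$, and \eqref{split} gives $N(\xi)\asymp|\xi_1|/L_\Om(e_1)+|\xi'|$. Hence $|J|\asymp L_\Om(e_1)$. As $|\Om|\asymp\operatorname{diam}(\Om)$, the assertion follows from \eqref{mom}.
\end{proof}

\section{Proofs of Examples \ref{exa1}, \ref{exa2}, \ref{exa3} and \ref{exa4}\label{sec5}}

\begin{proof}[Proof of Example \textup{\ref{exa1}}]
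Place the long diagonal on the $x_1$-axis. For $0<h\le1$, the cross-section has length at least $h$ on an interval of length $n(1-h)$. So
\begin{equation}\label{dist}
|\{t:\mu(t)\le\pi^2+\varepsilon\}|_1\asymp n\min\{\varepsilon,1\},\qquad\varepsilon>0.
\end{equation}
Hence $L_{\Om_n}(e_1)\asymp n^{1/3}$, and Corollary \ref{cor1}(ii) applies.

In the second case $\Om_n$ contains a rectangle with sides $\frac14n^{1/3}$ and $1-\frac12n^{-2/3}$, so $\lambda\le\pi^2+Cn^{-2/3}$. Its cross-sections lie in those of $R_n$. Theorem \ref{the1}(i) with $\mu_0=\pi^2$, and \eqref{dist} for $R_n$, give $P(\Om_n)\lesssim n^{-2/3}$. For the lower bound, note that $u^2\le\int|u\,\partial_ju|\,dx_j$ for $j=1,2$, so $\int u^4\le\|\partial_1u\|\,\|\partial_2u\|$. By H\"older's inequality and \eqref{slice},
\begin{equation*}
\|u\|_1^{-2}\le\int u^4\le(\delta(e_1)\lambda)^{1/2}\lesssim n^{-1/3}.\qedhere
\end{equation*}
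\end{proof}

\begin{proof}[Proof of Example \textup{\ref{exa2}}]
Constants may depend on $\alpha$. Suppose that $\Om(t)=(1-|t/a|^\alpha)^{1/\alpha}\omega$ for $|t|<a$, and is empty otherwise, where $a\ge\frac12$, and $\omega\ni0$ is convex with $\mu(\omega)\asymp1$. Then $\mu(t)-\mu(0)\gtrsim|t/a|^\alpha$, and the reverse inequality holds for $|t|\le a/2$. Let $l=a^{\alpha/(\alpha+2)}$, so that $(l/a)^\alpha=l^{-2}$. The inscribed cylinder $(-l/4,l/4)\times\Om(l/4)$ gives $\delta(e_1)\lesssim l^{-2}$. By Definition \ref{def1} and Lemma \ref{lemL},
\begin{equation}\label{power}
L_\Om(e_1)\asymp\ell(\Om)\asymp\delta(e_1)^{-1/2}\asymp a^{\alpha/(\alpha+2)}.
\end{equation}
The first assertion follows from Theorem \ref{the1}(iii) with $a=n/2$.

For the second we take $a_m=1$. For $j<m$, \eqref{power} in the direction $e_j$ gives $\delta(e_j)^{-1/2}\asymp a_j^{\alpha/(\alpha+2)}$. This also holds for $j=m$, since $\lambda\lesssim1$ and $L_\Om(e_m)\le2$. As $u$ is even in each variable, $N(\xi)^2=\sum_j\xi_j^2N(e_j)^2$. By \eqref{Nd}, \eqref{vol} and \eqref{mom}, $|\Om|E(\Om)\asymp\prod_ja_j^{\alpha/(\alpha+2)}$, while $|\Om|\asymp\prod_ja_j$.
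\end{proof}

\begin{proof}[Proof of Example \textup{\ref{exa3}}]
For the first family, $\mu(t)=\frac{\pi^2}4\big((1+t/n)^{-2}+(1-t/n)^{-2}\big)$ for $|t|<n$, so $L_\Om(e_1)\asymp n^{1/2}$. For the second, $\mu(t)$ is a fixed multiple of $(1-t/n)^{-2}$ for $0<t<n$, so $L_\Om(e_1)\asymp n^{1/3}$. Now apply Corollary \ref{cor1}(ii).
\end{proof}

\begin{proof}[Proof of Example \textup{\ref{exa4}}]
We have $\mu(t)\ge\pi^2-2\pi^2n^{-1}$ for $|t|<1$, and $\mu(t)\ge\pi^2$ otherwise. By \eqref{slice} and \eqref{trace},
\begin{equation*}
\lambda\ge\|\partial_1u\|^2+\pi^2-4\pi^2n^{-1}\|\partial_1u\|\ge\pi^2-4\pi^4n^{-2}.
\end{equation*}
Since $\mu(t)\le\pi^2$ for $|t|<n$, we get $\ell(\Om_n)\gtrsim n$, and $E(\Om_n)\asymp1$ by Theorem \ref{the1}(iii). If $\theta=(\cos\vartheta,\sin\vartheta)$, then $\Om_n$ contains a segment perpendicular to $\theta$ of length $\min\{2,(1+n^{-1})/|\cos\vartheta|\}$. So $\delta(\theta)\gtrsim n^{-1}+\sin^2\vartheta$ for large $n$. Hence $\int_{\mathbb S^1}\delta(\theta)^{-1}d\theta=O(n^{1/2})$, whereas $|\Om_n|\ge2n$.
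\end{proof}

\end{document}
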